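\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bfQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fX}{\mathfrak X}
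\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\Coul}{\mathrm{Coul}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\title[Quantum cohomology and affine lines in cluster varieties]{Quantum cohomology of quivers with potential and affine lines in cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cluster variety, quiver with potential, quasimap quantum cohomology, scattering diagram}

\begin{document}

\begin{abstract}
For every quiver with potential, we identify a canonical summand of the quasimap quantum critical cohomology with the ring of functions on a scheme of affine lines in the cluster variety. Its dimension is a coefficient of the cluster scattering diagram. If the quiver has a reddening sequence and the potential is nondegenerate, this summand is everything. In that case the exchange relations determine the quantum cohomology of the critical locus, in every generic phase and with no smoothness assumption.
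\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{1ex}

\section{Introduction}

\subsection{Motivation and background}

A quiver with potential $(\bfQ,W)$, a dimension vector $v$ and a generic stability condition $\theta$ determine a smooth quiver variety $X$, a function $w$ on $X$, and its critical locus $Z$. In their study of Seiberg duality, Benini, Park and Zhao \cite{BPZ} found that the Chern polynomials of the tautological bundles should behave in quantum cohomology like cluster variables. The resulting \emph{cluster algebra conjecture} predicts, among other things, an embedding of the cluster algebra of $\bfQ$ into $\QH(Z)[t]$. He and Zhang \cite{HZ} constructed it for flag varieties. Zhang and Zhou \cite{ZZ} gave a presentation of the quasimap quantum cohomology of $X$ and deduced the embedding for acyclic quivers, where $Z=X$.

An embedding supplies relations in quantum cohomology, but it does not say what the ring is. When $\bfQ$ has oriented cycles, $Z$ is usually singular, and its cohomology must be replaced by the critical cohomology of $(X,w)$. As emphasized in \cite{ZZ}, this space comes with neither a presentation nor an identity element; see also \cite{CZ}.

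We ask whether the cluster algebra determines the quantum cohomology itself. The answer is yes for all quivers with a reddening sequence. For an arbitrary quiver, it determines a canonical summand.

\subsection{Main ideas and results}

Let $\bfQ$ have no loops or oriented $2$-cycles, and let $v$ be primitive. We evaluate the K\"ahler parameters at elements $q_k$ of the Novikov field $K$ with valuations $\theta_k$, where $\theta$ is irrational. This evaluation is injective on power series, so we are working at the generic point of the phase $X$.

The quasimap quantum cohomology $\QH(X)$ acts on the critical cohomology by convolution, as in \cite{COZZ}. Write $\QH(X,w)$ for this module (Def.~\ref{def:QH}). It has a natural map to $\QH(X)$. Let $E$ be the Euler class of the space of quiver representations. There is a decomposition
\[
\QH(X,w)=\QH(X,w)^{\Coul}\oplus\QH(X,w)^{\Higgs}
\]
such that quantum multiplication by $E$ is invertible on the first summand and nilpotent on the second.

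On the cluster side, consider the exchange relations with principal coefficients,
\begin{equation}\label{eq:exchange}
x_kx_k'=\prod_{i\to k}x_i+y_k\prod_{k\to j}x_j ,
\end{equation}
with $y_k=\pm q_k$ as in \eqref{eq:div}. Removing from their solution set the locus where two of the $x_i$ vanish gives a model $\cA^\circ$ of the cluster variety. Let $\cL$ be the scheme of maps $f:\bA^1\to\cA^\circ$, up to translation of $\bA^1$, such that $x_i\circ f$ is monic of degree $v_i$ and all roots of these polynomials lie in one closed unit disc.

Finally, let $\Omega(v,\theta)$ be the coefficient of the monomial of degree $v$ in the wall function at $\theta$ of the cluster scattering diagram of \cite{GHKK}.

\begin{Theorem}[Thm.~\ref{thm:coulomb}]\label{intro:A}
For every quiver and every potential, $\QH(X,w)^{\Coul}$ maps isomorphically onto a direct factor of the ring $\QH(X)$. There is an isomorphism of rings
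\[
\QH(X,w)^{\Coul}\cong\cO(\cL),
\]
under which the Chern polynomial of the $i$-th tautological bundle becomes $x_i\circ f$. This ring has dimension $\Omega(v,\theta)$.
\end{Theorem}

Our main theorem shows that nothing else occurs for a large class of quivers.

\begin{Theorem}[Thm.~\ref{thm:main}]\label{intro:B}
Suppose that $\bfQ$ has a reddening sequence and that $W$ is nondegenerate. Then $\QH(X,w)^{\Higgs}=0$ for every primitive $v$ and generic $\theta$. Hence $\QH(X,w)$ is a commutative ring with identity, independent of $W$, and
\[
\Spec\QH(X,w)\cong\cL .
\]
\end{Theorem}

Thus all cluster variables are polynomials in $t$ over $\QH(X,w)$, and the coefficients of the initial ones generate the ring. Locally on the spectrum, the exchange relations are a complete set of relations. Reddening sequences exist for mutation-acyclic quivers, for Grassmannians and double Bruhat cells, and for triangulated surfaces other than once-punctured closed ones; see \cite{DK}. The hypothesis cannot be dropped, as the Markov quiver shows (\S\ref{sec:example}). Thm.~\ref{thm:framed} gives the equivariant version with frozen nodes, which covers the acyclic quivers of \cite{ZZ}.

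The proof has three steps. First, inserting $E$ forces a quasimap to consist of nilpotent representations. This makes the Coulomb summand independent of the potential, and the presentation of \cite{ZZ} then identifies it with $\cO(\cL)$. Second, we compute the length of $\cL$. The main point is a properness statement: the valuations of the differences of roots form an attractor flow tree, and irrationality of $\theta$ prevents roots at different nodes from colliding. Third, Davison's purity theorem \cite{Dav} shows that, given a reddening sequence, this length is already the dimension of the critical cohomology.

\begin{Remark}
Numerical relations between quiver moduli and rational curves go back to \cite{GPS,GP,RW}. The closest result is that of Arg\"uz and Bousseau \cite{AB2,AB3}, who equate Donaldson--Thomas invariants with log Gromov--Witten invariants of cluster varieties when the attractor invariants are trivial. Keel and Yu \cite{KY} recover cluster scattering diagrams from non-archimedean curve counts. Thm.~\ref{intro:B} shows that the curves themselves, with their scheme structure, form the spectrum of quantum cohomology. Our count uses the flow tree formula of \cite{AP,AB1}, a perturbation in the manner of \cite{GPS}, and a sum over partitions modelled on \cite{MPS}.
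\end{Remark}

We treat only the small quasimap product. We do not describe the Higgs summand when it is nonzero, and we do not address Seiberg duality for Gromov--Witten potentials.

\section{Quasimap quantum cohomology with a potential}\label{sec:QH}

\subsection{Quiver varieties}

Let $\bfQ$ be a finite quiver with node set $I$, without loops or oriented $2$-cycles. Sums and products indexed by $i\to j$ run over arrows. Let $e_k$ be the standard basis of $\bZ^I$, and put
\[
\omega(\gamma,\gamma')=\sum_{i\to j}(\gamma_i\gamma'_j-\gamma_j\gamma'_i).
\]
Fix a primitive $v\in\bN^I$. All our statements are trivial for $v=e_k$, so we assume $\sum v_i\ge2$. We call $\theta\in\bR^I$ \emph{generic} if
\[
\{\gamma\in\bZ^I:\theta(\gamma)=0\}=\bZ v .
\]
Every open chamber of $v^\perp$ contains such a point, and we fix one.

A representation of dimension $v$ is stable if $\theta$ is positive on its proper nonzero subrepresentations. Set
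\[
N=\bigoplus_{i\to j}\Hom(\bC^{v_i},\bC^{v_j}),\qquad G=\Big(\prod_i GL(v_i)\Big)\Big/\bC^*,\qquad X=N^{\mathrm{st}}/G .
\]
Then $X$ is the GIT quotient for any nearby rational stability condition. Let $X^{\ab}$ be the corresponding quotient by the maximal torus. Both are free quotients without strictly semistable points. Whenever we discuss quantum cohomology, we assume $X\neq\emptyset$. The map $\pi:X\to X_0=N/\!\!/G$ is projective, and $X^{\nil}=\pi^{-1}(0)$ parametrizes the nilpotent stable representations.

Let $\fS=\prod_i S_{v_i}$ be the Weyl group. Then
\[
R:=H^*_G(\mathrm{pt})=S^{\fS},\qquad S=\bC[\xi_{i,a}: i\in I,\ 1\le a\le v_i]\Big/\Big(\sum\xi_{i,a}\Big),
\]
and $R$ is a polynomial ring. We write
\[
c_i(t)=\prod_a(t+\xi_{i,a}),\qquad c_k^-=\prod_{i\to k}c_i,\qquad c_k^+=\prod_{k\to j}c_j,\qquad E=\prod_{i\to j}\prod_{a,b}(\xi_{j,b}-\xi_{i,a}).
\]
Up to sign, the Euler class $E$ of $N$ is the product over all arrows $i\to j$ of the resultants of $c_i$ and $c_j$.

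Let $K$ be the field of series $\sum_n a_n\epsilon^{r_n}$ with $a_n\in\bC$ and real exponents $r_n\to\infty$. It is complete and algebraically closed. Fix $q\in(K^*)^I$ with
\[
\val q_k=\theta_k,\qquad \prod_kq_k^{v_k}=1 .
\]
An effective curve class $d\in\pi_1(G)$ pairs nonnegatively with the whole open chamber of $\theta$. So only finitely many such classes have bounded $\theta$-degree, and we may substitute $q$ for the formal K\"ahler parameters $Q$.

We denote by $\QH(X)$ the space $H^*(X,K)$ with the product defined by three-pointed $(0+)$-stable quasimaps of genus zero \cite{CKM,ZZ}. Each $\tau\in R$ has a \emph{quantum tautological class} $\widehat\tau\in\QH(X)$. To define it, one pulls $\tau$ back along the evaluation to $[N/G]$ at a light marking, caps with the virtual class, and pushes forward to $X$ along a heavy marking \cite[\S2.2]{ZZ}. The map $\tau\mapsto\widehat\tau$ is a ring homomorphism.

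\subsection{Critical cohomology}

A potential $W$ is a finite linear combination of oriented cycles. Its trace $w$ is a function on $X_0$, and hence on $X$. We normalize vanishing cycles by $\varphi_w=(R\Gamma_{\{\operatorname{Re}w\le0\}}(-))|_{w=0}$, so that $\varphi_0$ is the identity. Put
\[
H(X,w)=H^*(X^{\nil},\varphi_w\bC_X).
\]
This is the usual critical cohomology if $Z\subset X^{\nil}$, or if $W$ is homogeneous for a positive grading of the arrows.

Let $\cF=R\pi_*\bC_X$, and let $\iota:\{0\}\to X_0$ be the inclusion. By properness, $H(X,w)$ is the cohomology of $\iota^*\varphi_w\cF$. Since scaling contracts $X_0$ to $0$, the natural maps $\iota^!\cF\to\iota^*\varphi_w\cF\to\iota^*\cF$ give
\begin{equation}\label{eq:maps}
H_c^*(X)\xrightarrow{\ \alpha\ }H(X,w)\xrightarrow{\ \beta\ }H^*(X).
\end{equation}

A quasimap from a connected projective curve has constant image in $X_0$. Therefore quantum multiplication by $a\in\QH(X)$ is convolution with the class
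\begin{equation}\label{eq:conv}
\sum_d q^d(\ev_1\times\ev_2)_*\big(\ev_3^*a\cap[Q_{0,3}(X,d)]^{\mathrm{vir}}\big)\in H_*^{\mathrm{BM}}(X\times_{X_0}X)\otimes K .
\end{equation}
The convolution algebra here is $\Ext^*(\cF,\cF)\otimes K$ \cite[\S8.6]{CG}. It acts on all three terms of \eqref{eq:maps}, compatibly with $\alpha$ and $\beta$. The WDVV relation is an identity of cycles on moduli spaces lying over $X_0$, so the classes \eqref{eq:conv} compose according to the quantum product. This is the quasimap version of the action in \cite[\S5.1]{COZZ}.

\begin{Definition}\label{def:QH}
The \emph{quantum critical cohomology} $\QH(X,w)$ is $H(X,w)\otimes K$ with this action of $\QH(X)$. Its \emph{Coulomb summand} and \emph{Higgs summand} are the image and the kernel of $\widehat E^{\,m}$ for $m\gg0$.
\end{Definition}

For $W=0$, the Coulomb summand is the direct factor $\QH(X)[\widehat E^{-1}]$ of the Artinian ring $\QH(X)$.

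\begin{Proposition}\label{prop:indep}
For every potential, $\beta$ restricts to an isomorphism
\[
\QH(X,w)^{\Coul}\xrightarrow{\ \sim\ }\QH(X)[\widehat E^{-1}].
\]
\end{Proposition}

\begin{proof}
The class $E$ is the fundamental class of $[\{0\}/G]\subset[N/G]$. Its pullback along a light marking is therefore supported on quasimaps whose section vanishes at that marking. Such quasimaps lie over $0\in X_0$. So $\widehat E$ lifts to cohomology with supports in $X^{\nil}$.

It follows that the class \eqref{eq:conv} for $a=\widehat E$ comes from a class $\kappa$ in
\[
H_*(X^{\nil}\times X^{\nil})\otimes K=\Hom^*(\iota^*\cF,\iota^!\cF)\otimes K .
\]
In other words, the corresponding endomorphism of $\cF$ factors as
\[
\cF\to\iota_*\iota^*\cF\xrightarrow{\kappa}\iota_*\iota^!\cF\to\cF .
\]
Hence $\widehat E$ acts as $(\alpha\kappa)\beta$ on $\QH(X,w)$ and as $\beta(\alpha\kappa)$ on $\QH(X)$. On the summands where $\widehat E$ is invertible, $\beta$ thus has inverse $\widehat E^{-1}\alpha\kappa$.
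\end{proof}

\subsection{The Coulomb summand via abelianization}

Define
\begin{equation}\label{eq:Phi}
\Phi_{k,a}=\frac{\prod_{i\to k}\prod_b(\xi_{k,a}-\xi_{i,b})}{\prod_{k\to j}\prod_b(\xi_{j,b}-\xi_{k,a})},\qquad z_{k,a}=(-1)^{v_k-1}q_k .
\end{equation}
We have $\prod\Phi_{k,a}=\prod z_{k,a}=1$. So the monomials $\Phi^d$ and $z^d$ make sense for every cocharacter $d$ of the maximal torus. Let $\partial:S\to R$ be antisymmetrization followed by division by the product $\Delta$ of the positive roots.

\begin{Theorem}[{\cite[Thm.~1.2]{ZZ}}]\label{thm:ZZ}
With formal K\"ahler parameters, $\tau\mapsto\widehat\tau$ identifies the quasimap quantum cohomology of $X$ with $R[\![Q]\!]/J$. The ideal $J$ is generated by the elements $\partial(gF_d)$, where $g\in S$, the class $d$ is effective for $X^{\ab}$, and
\[
F_d=\prod_{\langle\chi,d\rangle>0}\chi^{\langle\chi,d\rangle}-z^d\prod_{\langle\chi,d\rangle<0}\chi^{-\langle\chi,d\rangle}.
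\]
Here $\chi$ runs over the weights of $N$, and $z$ is given by \eqref{eq:Phi} with $Q$ in place of $q$. The same holds equivariantly for a torus commuting with $G$.
\end{Theorem}

Let $\cM\subset\Spec(R\otimes K)[E^{-1}]$ be the closed subscheme defined by the conditions
\begin{equation}\label{eq:div}
c_k\ \text{ divides }\ c_k^-+y_kc_k^+,\qquad y_k:=(-1)^{\deg c_k^--v_k}q_k\qquad(k\in I).
\end{equation}
Call a point of $\cM$ \emph{integral} if all the $\xi_{i,a}$ have nonnegative valuation.

\begin{Proposition}\label{prop:pres}
The integral points of $\cM$ are isolated and finite in number. If $\cL\subset\cM$ is the open and closed subscheme that they form, then
\[
\QH(X)[\widehat E^{-1}]\cong\cO(\cL).
\]
Moreover, multiplication by $\Delta$ identifies $\cO(\cM)$ with the $\fS$-anti-invariant part of
\[
(S\otimes K)[E^{-1}]\big/(\Phi_{k,a}-z_{k,a}).
\]
\end{Proposition}

\begin{proof}
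Let $K\langle R\rangle$ be the Tate algebra on a set of free homogeneous generators of $R$. Quantum multiplication by each generator preserves the lattice of cohomology classes with coefficients of nonnegative valuation. So $\tau\mapsto\widehat\tau$ extends to a surjection $K\langle R\rangle/J\to\QH(X)$. The substitution $R[\![Q]\!]\to K\langle R\rangle$ induces its inverse. Thus $\Spec\QH(X)$ is the part of the scheme $V(J)\subset\Spec R\otimes K$ lying in the closed unit polydisc, and this part is finite. We must show that $V(J)=\cM$ wherever $E$ is invertible.

The effective classes of $X^{\ab}$ generate the cocharacter lattice. Indeed, $\theta$ lies in the cone spanned by some linearly independent weights of $N$. These weights form a $\bZ$-basis, since the torus acts freely on the semistable locus, and the dual basis consists of effective classes. After inverting $E$, the element $F_d$ is a unit times $\Phi^d-z^d$. So the $F_d$ generate the ideal $J^{\ab}=(\Phi_{k,a}-z_{k,a})$, and $J=\partial(J^{\ab})$.

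The $R$-module $S$ is free, and $(g,g')\mapsto\partial(gg')$ is a perfect pairing on it. Hence $J$ is the smallest ideal whose extension to $S$ contains $J^{\ab}$. The equation $\Phi_{k,a}=z_{k,a}$ says that $c_k^-+y_kc_k^+$ vanishes at $t=-\xi_{k,a}$. For any $R$-algebra $A$, this substitution embeds $A[t]/(c_k)$ in $S\otimes_RA$. So $J$ is the ideal of \eqref{eq:div}.

The last assertion holds because the anti-invariant parts of $S$ and $J^{\ab}$ are $\Delta R$ and $\Delta\,\partial(J^{\ab})$.
\end{proof}

\section{Counting solutions of the exchange relations}\label{sec:count}

In this section we compute the length of $\cL$. The variety $X$ plays no role and may be empty.

\subsection{Scattering diagrams and flow trees}

Let $\mathfrak g$ be the completed Lie algebra spanned by symbols $Y^\gamma$, $\gamma\in\bN^I\setminus0$, with
\[
[Y^\gamma,Y^{\gamma'}]=\omega(\gamma,\gamma')Y^{\gamma+\gamma'}.
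\]
The \emph{cluster scattering diagram} \cite{GHKK} is the consistent diagram in $\bR^I$ whose only incoming walls are the hyperplanes $e_k^\perp$, carrying the elements
\begin{equation}\label{eq:initial}
\exp\sum_{m\ge1}\frac{(-1)^{m-1}}{m^2}Y^{me_k}.
\end{equation}
We fix orientations so that, for the quiver $1\to2$, the outgoing wall lies in $\{\theta_2>0\}$. This is where stable representations of dimension $(1,1)$ exist. Let $\Omega(v,\theta)$ be the coefficient of $Y^v$ in the logarithm of the element attached to $\theta$. As $v$ is primitive, the wall function at $\theta$ is $1+\Omega(v,\theta)Y^v+\cdots$.

A \emph{partition} $\lambda$ of $v$ is an unordered decomposition
\[
v=\gamma_1+\dots+\gamma_n,\qquad \gamma_a=m_ae_{k(a)},\quad m_a\ge1 .
\]
We call the indices $a$ \emph{particles}, and write $\gamma_C=\sum_{a\in C}\gamma_a$ for a set $C$ of particles. The group $\Aut\lambda$ consists of the permutations preserving the $\gamma_a$. Partitions are the cycle types of elements of $\fS$.

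Consider a rooted binary tree with leaves $1,\dots,n$. Identify each vertex with the set of leaves below it, and let $a\wedge b$ be the smallest vertex containing $a$ and $b$. Given $\theta'\in\bR^n$ with $\sum\theta'_a=0$, we look for \emph{levels} $\ell(C)$ of the internal vertices such that
\begin{equation}\label{eq:flow}
\sum_{b\ne a}\omega(\gamma_b,\gamma_a)\,\ell(a\wedge b)=\theta'_a\qquad(1\le a\le n).
\end{equation}
Let $C',C''$ be the children of $C$. The sum of \eqref{eq:flow} over $a\in C'$ involves only $\omega(\gamma_{C''},\gamma_{C'})\ell(C)$ and the levels of the ancestors of $C$. Choosing one child at each vertex is a unimodular change of basis in $\bZ^n/\bZ(1,\dots,1)$. It makes the system triangular, so its determinant has absolute value
\[
\mu=\prod_C|\omega(\gamma_{C'},\gamma_{C''})| .
\]
The tree is a \emph{flow tree} if $\mu\ne0$ and the levels are positive and increase strictly from parent to child. Let $F_\lambda(\theta')$ be the sum of $\mu$ over all flow trees.

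The flow tree formula for consistent scattering diagrams, applied to \eqref{eq:initial}, reads as follows. We use the version in which the stability condition is perturbed.

\begin{Proposition}[{\cite[Thm.~1.2 and its version for scattering diagrams]{AB1}}]\label{prop:flow}
For each $\lambda$, let $\theta'_\lambda$ be a sufficiently small general perturbation of $(\theta(\gamma_a))_a$ with sum zero. Then
\[
\Omega(v,\theta)=\sum_\lambda\frac{F_\lambda(\theta'_\lambda)}{|\Aut\lambda|}\prod_a\frac{(-1)^{m_a-1}}{m_a^2}.
\]
\end{Proposition}

\subsection{Valuations of roots}

Fix $\lambda$, and restrict \eqref{eq:Phi} to the fixed locus of a permutation of type $\lambda$. There is now one coordinate $\xi_a$ for each particle, taken up to a common translation, and
\[
\Phi_a=\pm\prod_b(\xi_a-\xi_b)^{\omega(\gamma_b,\gamma_a)/m_a}.
\]
Factors with exponent zero are omitted here and below. Put $r_{ab}=\val(\xi_a-\xi_b)\in\bR\cup\{\infty\}$. The equations $\Phi=z$ imply
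\begin{equation}\label{eq:trop}
\sum_b\omega(\gamma_b,\gamma_a)\,r_{ab}=\theta(\gamma_a)\qquad(1\le a\le n).
\end{equation}
The right side is not general in $\bR^n$, because particles at the same node share a K\"ahler parameter. The following lemma controls the solutions nevertheless.

\begin{Lemma}\label{lem:bound}
There is a constant $B$ with the following property. Suppose that $\xi\in K^n$ has $\xi_a\neq\xi_b$ whenever $\omega(\gamma_a,\gamma_b)\ne0$, and that it satisfies \eqref{eq:trop}. Then:
\begin{enumerate}[label=\arabic*)]
\item $|r_{ab}|\le B$ whenever $k(a)\ne k(b)$. In particular, roots at different nodes are distinct.
\item $\min_{a,b}r_{ab}\neq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Call a pair $(h,\gamma)$, with $h\in\bR^I$ and $0\ne\gamma\in\bZ^I$, \emph{good} if
\[
\{\gamma'\in\bQ^I: h(\gamma')=\omega(\gamma,\gamma')=0\}=\bQ\gamma .
\]
The pair $(\theta,v)$ is good. Goodness is preserved when a multiple of $\omega(\gamma,-)$ is added to $h$. It is also preserved when $\gamma$ is replaced by any nonzero $\gamma'\in\bZ^I$ with $h(\gamma')=0$. Indeed, $\ker h\cap\bQ^I$ is either the line $\bQ\gamma$ or a plane on which $\omega$ is nondegenerate.

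The sets $\{b:r_{ab}\ge r\}$, for $r\in\bR\cup\{\infty\}$, form a rooted tree under inclusion. Give a vertex $C$ the level $\ell(C)=\min_{a,b\in C}r_{ab}$. The leaves are the vertices of infinite level. The root is not a leaf, since otherwise \eqref{eq:trop} would give $\theta(\gamma_a)=0$ for every $a$. For an internal vertex $C$ and any $a\in C$, put
\[
h_C=\theta-\sum_b\min\{\ell(C),r_{ab}\}\,\omega(\gamma_b,-).
\]
This does not depend on $a$. At the root, and for an internal child $C'$ of $C$, we have
\begin{equation}\label{eq:h}
h_{\mathrm{root}}=\theta-\ell(\mathrm{root})\,\omega(v,-),\qquad h_{C'}=h_C-\big(\ell(C')-\ell(C)\big)\,\omega(\gamma_{C'},-).
\end{equation}
Sum \eqref{eq:trop} over the particles of any child $C'$ of $C$. The terms with $b\in C'$ cancel by skew-symmetry, and we get
\begin{equation}\label{eq:balance}
h_C(\gamma_{C'})=0 .
\end{equation}
By induction from the root, all the pairs $(h_C,\gamma_C)$ and $(h_C,\gamma_{C'})$ are good. At the root, \eqref{eq:balance} proves 2), because $\theta(\gamma_{C'})\ne0$.

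Let $C'$ be a leaf with parent $C$. The particles of $C'$ have pairwise zero pairings. So for $a\in C'$ we have $\omega(\gamma_{C'},\gamma_a)=0$, and \eqref{eq:trop} gives $h_C(\gamma_a)=0$. By goodness, $\gamma_a$ is proportional to $\gamma_{C'}$. Hence all particles of a leaf belong to the same node.

Call $C$ \emph{active} if it has a child $C'$ with $\gamma_{C'}\notin\bQ\gamma_C$. In that case $\omega(\gamma_C,\gamma_{C'})$ is a nonzero integer, by goodness and \eqref{eq:balance}. We claim that $\ell(C)$ and $h_C$ are bounded on active vertices, independently of $\xi$.

The root is active because $v$ is primitive, and its level is $\theta(\gamma_{C'})/\omega(v,\gamma_{C'})$. Let $C$ be another active vertex, and let $C_0$ be its nearest active ancestor. Each vertex after $C_0$ on the path to $C$ has dimension vector $\nu\gamma_C$ for some $\nu\ge1$. So \eqref{eq:h} gives
\[
h_C=h_{C_0}-p\,\omega(\gamma_C,-),\qquad p\ge\ell(C)-\ell(C_0)>0 .
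\]
By \eqref{eq:balance}, $p=h_{C_0}(\gamma_{C'})/\omega(\gamma_C,\gamma_{C'})$. The claim follows by induction, since the tree has depth at most $n$.

Finally, let $k(a)\ne k(b)$. The leaves containing $a$ and $b$ have non-proportional dimension vectors. So $a\wedge b$ is active or has an active descendant. Thus $r_{ab}=\ell(a\wedge b)$ lies between the levels of two active vertices, which proves 1).
\end{proof}

\subsection{The abelian count}

Let
\[
U_\lambda=\{\xi\in\bA^n:\xi_a\ne\xi_b\text{ if }k(a)\ne k(b)\}/\text{translation},\qquad \bT_\lambda=\Big\{z'\in\mathbb G_m^n:\prod (z_a')^{m_a}=1\Big\}.
\]
Both are smooth of dimension $n-1$. Since $\gcd(m_a)=1$, the group $\bT_\lambda$ is a torus. By Lemma~\ref{lem:bound}, the fibre of $\Phi:U_\lambda\to\bT_\lambda$ over $z$ contains all solutions with $E\ne0$. Its integral points are those with all $r_{ab}>0$.

\begin{Proposition}\label{prop:abelian}
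The fibre $\Phi^{-1}(z)\subset U_\lambda$ is finite, and its integral part has length
\[
D_\lambda=F_\lambda(\theta'_\lambda)\Big/\prod_am_a .
\]
\end{Proposition}

\begin{proof}
We first show that $z$ may be perturbed. The differences $\xi_a-\xi_b$ with $k(a)\ne k(b)$ embed $U_\lambda$ as a closed subvariety of a torus. Its tropicalization $\Sigma$ is a finite fan, on which $\val\Phi$ is a linear map $L$. By Lemma~\ref{lem:bound}, the fibre of $L|_\Sigma$ over $\val z$ is bounded. So $L$ is proper on every closed cone of $\Sigma$ whose image contains $\val z$. The images of the other cones miss a neighbourhood of $\val z$. Consequently, for a small polytope $P$ around $\val z$, the set $\Sigma\cap L^{-1}(P)$ is compact. After shrinking $P$, part 2) of the lemma shows that this set avoids $\{\min r_{ab}=0\}$.

Pass to Berkovich spaces. Over the connected affinoid $\val^{-1}(P)\subset\bT_\lambda^{\mathrm{an}}$, the map $\Phi$ has compact source and no relative boundary. It is therefore proper, and being affinoid, it is finite. It is flat, since both varieties are smooth of the same dimension. The locus $\{\min r_{ab}>0\}$ is open and closed in the source. So the length of the integral part of the fibre is constant over $\val^{-1}(P)$; compare \cite{Rab}.

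Now choose $z'$ over $P$ such that $\theta'=(m_a\val z'_a)_a$ is general. In a solution of $\Phi=z'$, particles at the same node are also distinct, since $\xi_a=\xi_b$ would force $z'_a=z'_b$. The tree of the solution satisfies \eqref{eq:flow}. As $\theta'$ is general, this tree has $n-1$ internal vertices and the system is nonsingular. So the tree of an integral solution is a flow tree.

Fix a flow tree. For each internal vertex $C$, choose $a,b$ with $a\wedge b=C$ and put $\eta_C=\xi_a-\xi_b$. The $\eta_C$ are coordinates on $U_\lambda$. On the domain $\val\eta_C=\ell(C)$, every difference $\xi_a-\xi_b$ equals $\pm\eta_{a\wedge b}$ plus terms of higher valuation. So to leading order $\Phi$ is a translate of a homomorphism $\mathbb G_m^{n-1}\to\bT_\lambda$.

The map $(z'_a)\mapsto((z_a')^{m_a})$ from $\bT_\lambda$ to the torus $\{\prod_a z'_a=1\}$ has degree $\prod m_a$. Its composite with our homomorphism has exponent matrix \eqref{eq:flow}, and so has degree $\mu$. The leading order equations therefore have $\mu/\prod m_a$ solutions, all simple. By Hensel's lemma, each lifts to exactly one solution, which is simple. Summing over flow trees completes the proof.
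\end{proof}

\subsection{The non-abelian count}

\begin{Theorem}\label{thm:count}
The scheme $\cM$ is finite, and the polynomials $c_i$ are pairwise coprime on it. Its integral part $\cL$ has length $\Omega(v,\theta)$.
\end{Theorem}

\begin{proof}
Write $\Phi:U\to\bT$ for the map attached to the partition with all $m_a=1$. The first two assertions follow from Lemma~\ref{lem:bound} and Prop.~\ref{prop:abelian} for this partition. Let $A$ be the coordinate ring of the integral part of $\Phi^{-1}(z)$. The algebraic argument in the last two paragraphs of the proof of Prop.~\ref{prop:pres} identifies $\cO(\cL)$ with the anti-invariant part of $A$. Hence
\[
\dim\cO(\cL)=\frac1{|\fS|}\sum_{\sigma\in\fS}\sgn(\sigma)\tr(\sigma\mid A).
\]

Let $\sigma$ have type $\lambda$, so that $U^\sigma=U_\lambda$ and $\bT^\sigma=\bT_\lambda$. We claim that $\tr(\sigma\mid A)=D_\lambda$. This is an algebraic statement in characteristic zero, so we may check it over $\bC$. Points not fixed by $\sigma$ contribute nothing to the trace.

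At a fixed point, the tangent spaces of $U$ and $\bT$ are isomorphic representations of $\sigma$: each is the permutation representation minus a trivial summand. In linearizing coordinates, $\Phi$ is thus a finite equivariant germ $(V,0)\to(V,0)$. Deform it to $\Phi+\delta\cdot\mathrm{id}-c$, with $\delta\in\bC$ and $c\in V^\sigma$ small and general. The zero schemes form a flat family, so the trace does not change.

The fixed zeros of the deformed map are simple, because $\det(d\Phi+\delta)$ does not vanish identically on $V^\sigma\times\bC$. Each contributes $1$ to the trace, and their number is the multiplicity of $\Phi|_{V^\sigma}$. This proves the claim.

Elements of type $\lambda$ have sign $\prod(-1)^{m_a-1}$, and their proportion in $\fS$ is $1/(|\Aut\lambda|\prod m_a)$. By Prop.~\ref{prop:abelian}, we obtain exactly the sum in Prop.~\ref{prop:flow}.
\end{proof}

\section{Cluster varieties and quantum critical cohomology}

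\subsection{From $\QH$ to affine lines}

\begin{Definition}
Let $\cA^\circ_{\mathrm{prin}}$ be the open subset of the affine variety \eqref{eq:exchange}, with coordinates $x_k,x'_k,y_k^{\pm1}$, on which at most one of the $x_i$ vanishes. Let $\cA^\circ$ be its fibre over the values $y_k\in K^*$ given in \eqref{eq:div}.
\end{Definition}

On the chart where $x_i\ne0$ for all $i\ne k$, the regular functions are those which are Laurent polynomials both in the initial cluster and in its $k$-th mutation. Principal coefficients have full rank. So, by the theorem on upper bounds \cite{BFZ}, the ring $\cO(\cA^\circ_{\mathrm{prin}})$ is the upper cluster algebra with principal coefficients.

\begin{Theorem}\label{thm:coulomb}
Let $(\bfQ,W)$ be any quiver with potential.
\begin{enumerate}[label=\arabic*)]
\item The scheme $\cM$ parametrizes the maps $f:\bA^1\to\cA^\circ$, up to translation, for which each $x_i\circ f$ is monic of degree $v_i$. The universal map has $x_i\circ f=c_i$.
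\item We have $\QH(X,w)^{\Coul}\cong\QH(X)[\widehat E^{-1}]\cong\cO(\cL)$, and this ring has dimension $\Omega(v,\theta)$.
\end{enumerate}
In particular, $x_i\mapsto c_i(t)$ defines a homomorphism from the upper cluster algebra with principal coefficients to $\QH(X,w)^{\Coul}[t]$.
\end{Theorem}

\begin{proof}
We fix the translation by requiring that the sum of all roots be zero. By Thm.~\ref{thm:count}, the resultant of $c_i$ and $c_j$ is a unit on $\cM$ for all $i\ne j$. Hence
\[
x_k=c_k,\qquad x'_k=(c_k^-+y_kc_k^+)/c_k
\]
defines a map $\cM\times\bA^1\to\cA^\circ$. Conversely, a family of maps as in 1) gives pairwise coprime monic polynomials satisfying \eqref{eq:div}, and hence a map from its base to $\cM$. The two constructions are inverse to each other, since a monic polynomial is not a zero divisor. This proves 1).

Part 2) combines Prop.~\ref{prop:indep}, Prop.~\ref{prop:pres} and Thm.~\ref{thm:count}. The homomorphism is pullback along the universal map.
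\end{proof}

\subsection{Reddening sequences}

A sequence of mutations is \emph{reddening} if all $c$-vectors of the final seed are negative. A potential is \emph{nondegenerate} if no $2$-cycles survive under any sequence of mutations. Nondegenerate potentials always exist \cite{DWZ}.

We recall two results from Donaldson--Thomas theory. Let $\fX_\gamma$ be the stack of representations of $\bfQ$ of dimension $\gamma$. Put
\[
\cH_\gamma=H_c^*\big(\fX_\gamma^{\nil},\varphi_w\bQ[\dim\fX_\gamma]\big)^\vee,\qquad \mathcal P=\sum_{\gamma,j}\dim\cH^j_\gamma\;s^j\,Y^\gamma .
\]
The Poincar\'e series $\mathcal P$ lives in the completed quantum torus with $Y^\gamma Y^{\gamma'}=s^{-\omega(\gamma,\gamma')}Y^{\gamma+\gamma'}$. For a single node it is the quantum dilogarithm
\[
\bE(Y)=\prod_{j\ge0}(1+s^{2j+1}Y)=\exp\sum_{m\ge1}\frac{(-1)^{m-1}Y^m}{m(s^{-m}-s^m)} .
\]

\begin{enumerate}[label=(\alph*)]
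\item For any stability condition, $\mathcal P$ is the product, ordered by slope, of the corresponding series for the stacks of semistable representations. This is the cohomological wall-crossing theorem \cite[Thm.~B]{DM}, for the Serre subcategory of nilpotent representations.

\item Suppose that $W$ is nondegenerate and that a reddening sequence mutates at the $c$-vectors $\varepsilon_1\gamma_1,\dots,\varepsilon_l\gamma_l$, where $\gamma_j\in\bN^I$ and $\varepsilon_j=\pm1$. Then $\mathcal P$ is the ordered product of the $\bE(Y^{\gamma_j})^{\varepsilon_j}$.
\end{enumerate}

Statement (b) is the reddening case of the results of Davison \cite{Dav}, which build on \cite{Nag,Efi}. To any mutation sequence there is attached a torsion-free class of nilpotent modules over the Jacobian algebra. Its weight series implements the quantum mutations by conjugation, and so is the corresponding product of dilogarithms. Davison proves that its vanishing cycle cohomology is pure, as is that of the framed moduli spaces which approximate it. So the weight series is the Poincar\'e series. For a reddening sequence, the torsion-free class contains all finite-dimensional nilpotent modules.

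The next proposition is the cohomological form of the comparison of scattering diagrams in \cite{Mou}.

\begin{Proposition}\label{prop:dim}
If $\bfQ$ has a reddening sequence and $W$ is nondegenerate, then $\dim H(X,w)=\Omega(v,\theta)$. Here $X$ may be empty.
\end{Proposition}

\begin{proof}
Let $\mathfrak g_s$ be the completed span of the elements $Y^\gamma/(s^{-1}-s)$ over the ring of rational functions regular at $s=1$. It is a Lie algebra, and its reduction at $s=1$ is $\mathfrak g$. By (b), $\mathcal P\in\exp\mathfrak g_s$.

The reddening sequence gives a path through the cluster chambers from the positive to the negative orthant. Its $j$-th wall carries the element \eqref{eq:initial} with $\gamma_j$ in place of $e_k$ \cite{GHKK}. So the reduction of $\mathcal P$ is the total path-ordered product of the cluster scattering diagram.

Every element of $\exp\mathfrak g_s$ factors uniquely into three terms, supported on $\theta(\gamma)>0$, $\theta(\gamma)=0$ and $\theta(\gamma)<0$. This factorization commutes with reduction at $s=1$. For the total product of a consistent diagram, the middle term is the element attached to $\theta$ \cite[\S1.2]{GHKK}. Our orientation convention makes the order of the factors agree with that in (a).

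By (a), the middle term of $\mathcal P$ is the series of $\theta$-semistable representations with $\theta(\gamma)=0$. In degrees at most $v$, one may replace $\theta$ by a nearby rational point for this purpose. The semistable stack of dimension $v$ is $X\times B\bC^*$, and $X^{\nil}$ is compact. So the middle term is
\[
1+\frac{p(s)}{s^{-1}-s}\,Y^v+\cdots,
\]
where $p$ is a Laurent polynomial with $p(1)=\dim H(X,w)$. Reducing at $s=1$ gives $p(1)=\Omega(v,\theta)$.
\end{proof}

\begin{Theorem}\label{thm:main}
Suppose that $\bfQ$ has a reddening sequence and that $W$ is nondegenerate. Then $\QH(X,w)^{\Higgs}=0$. The map $\beta$ identifies $\QH(X,w)$ with a direct factor of the ring $\QH(X)$, and
\[
\QH(X,w)\cong\cO(\cL).
\]
\end{Theorem}

\begin{proof}
By Thm.~\ref{thm:coulomb} and Prop.~\ref{prop:dim}, the Coulomb summand and the whole space both have dimension $\Omega(v,\theta)$. So they coincide, and Thm.~\ref{thm:coulomb} gives the rest.
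\end{proof}

\subsection{Example: oriented triangles}\label{sec:example}

Take two arrows $1\to2$, two arrows $2\to3$, and $m$ arrows $3\to1$. Let $v=(1,1,1)$ and $\theta_1<0<\theta_3$. Then $X$ is the total space of $\cO(-1,-1)^{\oplus m}$ over $\bP^1\times\bP^1$, so $\QH(X)$ has dimension $4$. With $a=\xi_2-\xi_1$ and $b=\xi_3-\xi_2$, the scheme $\cM$ is given by
\[
a^2=q_2b^2,\qquad b^2=q_3(-a-b)^m,\qquad ab(a+b)\neq0 .
\]
Let $W$ be a general cubic potential.

For $m=1$, the quiver is mutation-acyclic and $Z\cong\bP^1$. There are two solutions, $b=-q_3(1\pm\sqrt{q_2})$, and both are integral. They account for all of $H^*(Z)$.

For $m=2$, we get the Markov quiver, which has no reddening sequence. Now $Z$ consists of two points, while $\cM$ is empty. So $\QH(X,w)$ is nonzero and equals its Higgs summand.

\section{Frozen nodes and equivariant parameters}

We now pass to the setting of \cite{ZZ}. Let $\bfQ$ have gauge nodes $I$ and frozen nodes $F$, with no arrows between frozen nodes. Splitting a frozen node into nodes of dimension one changes neither $X$ nor the flavor torus. So we assume that all frozen dimensions are $1$, and $T=(\bC^*)^F$.

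Now $G=\prod_{i\in I}GL(v_i)$, and $v\in\bN^I$ is arbitrary. The coordinates of $\theta=\val q\in\bR^I$ are taken linearly independent over $\bQ$. We work $T$-equivariantly and specialize the equivariant parameters to general complex numbers $u_f$. The roots $\xi$ are no longer taken up to translation, and $c_f=t+u_f$. Define $\cM$, $\cL$ and $\cA^\circ$ as before, imposing \eqref{eq:div} and \eqref{eq:exchange} only at gauge nodes.

For $f\in F$, let $\bfQ_f$ be the full subquiver on $I\cup\{f\}$, regarded as a quiver without frozen nodes. For $\gamma\in\bN^I$, the stability condition $(\theta,-\theta(\gamma))$ is generic for the primitive vector $\gamma+e_f$. Let $X_f(\gamma)$ and $\Omega_f(\gamma)$ be the corresponding quiver variety and scattering coefficient.

\begin{Theorem}\label{thm:framed}
For every potential, $\QH_T(X,w)^{\Coul}\cong\cO(\cL)$. The scheme $\cL$ parametrizes the integral affine lines in $\cA^\circ$ with $x_f=t+u_f$ and with $x_i$ monic of degree $v_i$. Its length is
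\begin{equation}\label{eq:framed}
\sum_{v=\sum_f\gamma^f}\ \prod_{f\in F}\Omega_f(\gamma^f).
\end{equation}
If each $\bfQ_f$ has a reddening sequence and $W$ restricts to a nondegenerate potential on it, then $\QH_T(X,w)\cong\cO(\cL)$.
\end{Theorem}

\begin{proof}
The proofs of Prop.~\ref{prop:indep} and Prop.~\ref{prop:pres} are valid $T$-equivariantly. They give the first assertion.

To count, fix a partition of $v$ and consider integral configurations for which $\val\Phi$ is near $\val z$. Group the particles by the residue class of $\xi_a$. Suppose that a class $C$ contains none of the $u_f$. Summing the valuation equations over $C$ gives $\sum_{a\in C}\theta'_a=0$. This is impossible, since the sum is close to $\theta(\gamma_C)\ne0$. So every particle lies in the open unit disc around exactly one $u_f$. In particular, the integral locus is open and closed.

Differences between distinct discs have valuation zero. Hence the particles near $u_f$, together with $u_f$ itself, satisfy the valuation equations of $\bfQ_f$. The equation at $f$ follows from the others by skew-symmetry. Lemma~\ref{lem:bound} applies to each disc separately and gives coprimality, and with it the description of $\cL$ as in Thm.~\ref{thm:coulomb}. The properness argument of Prop.~\ref{prop:abelian} also applies to each disc.

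After perturbing $z$, the leading order equations decouple into one system for each disc. So $D_\lambda$ is the sum, over all assignments of the particles to frozen nodes, of the product of the numbers in Prop.~\ref{prop:abelian}. A permutation $\sigma\in\fS$ together with an assignment of its cycles is the same as a division of the roots among the frozen nodes together with a permutation of each part. The character sum in the proof of Thm.~\ref{thm:count} therefore gives \eqref{eq:framed}.

Finally, $X^T=\bigsqcup\prod_fX_f(\gamma^f)$, and on each component $w$ is the sum of the potentials of the factors. Localization and the Thom--Sebastiani theorem give
\[
\dim\QH_T(X,w)=\sum_{v=\sum_f\gamma^f}\ \prod_f\dim H(X_f(\gamma^f),w).
\]
Under the last hypothesis, this equals \eqref{eq:framed} by Prop.~\ref{prop:dim}. So the Higgs summand vanishes.
\end{proof}

\begin{Remark}
If $\bfQ$ is acyclic, then so is each $\bfQ_f$, and $W=0$. Thm.~\ref{thm:framed} then shows that the exchange relations of \cite[Thm.~1.3]{ZZ} determine all of $\QH_T(X)$ at generic parameters.
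\end{Remark}

\end{document}
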